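\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title[Exact cloaking by hypoelliptic conductivities]{Exact cloaking by smooth hypoelliptic conductivities structured on H\"ormander vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth hypoelliptic medium can cloak. In every sufficiently large dimension we construct smooth vector fields $Y_i$, satisfying H\"ormander's condition everywhere, such that $\sum Y_i^*Y_i$ equals $-\Delta$ in the unit ball and outside the ball of radius $2$, while \emph{every} solution in the larger ball is constant in the smaller one. Hence the full Dirichlet-to-Neumann map is independent of the content of the unit ball, although the medium is smooth and has no insulating surface. The proof transports information in the central variables of a free nilpotent group, in order to cancel the transmission of infinitely many modes at once.
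\end{abstract}
\maketitle

\section{Introduction}

\noindent\textbf{Visibility and cloaking for elliptic conductivities}\smallskip

\noindent Let $\Omega\subset\R^n$ be a smooth bounded domain and $\sigma$ a field of symmetric nonnegative matrices. Put $\mathcal L_\sigma=-\operatorname{div}\sigma\nabla$. The Dirichlet-to-Neumann map $\Lambda_\sigma$ is defined by the quadratic form
\[
\langle\Lambda_\sigma f,f\rangle=\inf\Big\{\int_\Omega\sigma\nabla u\cdot\nabla u:\ u|_{\partial\Omega}=f\Big\}.
\]
Calder\'on's problem \cite{Ca} asks what $\Lambda_\sigma$ reveals about $\sigma$. If $n\ge3$ and $\sigma$ is smooth and positive definite, it reveals everything, up to a change of variables. See \cite{SU} for scalar $\sigma$, \cite{LU} for analytic $\sigma$, and the recent preprint \cite{O1} for the general case.

At the other extreme lies \emph{cloaking}, where $\Lambda_\sigma$ does not depend at all on what is placed in some region. Greenleaf, Lassas and Uhlmann \cite{GLU} obtained this with conductivities that are singular on a closed surface, across which no current flows. The border between the two behaviours has been studied in terms of regularity and of the rate of degeneration \cite{ALP,Re}.
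\bigskip

\noindent\textbf{Hypoelliptic conductivities}\smallskip

\noindent There is a classical way of giving up ellipticity without insulating anything.

\begin{definition}
A \emph{H\"ormander conductivity} is a field $\sigma=\sum Y_i\otimes Y_i$, where the $Y_i$ are finitely many smooth real vector fields whose iterated commutators span the tangent space at every point.
\end{definition}

Then $\mathcal L_\sigma=\sum Y_i^*Y_i$ is hypoelliptic \cite{Ho}. It satisfies the strong maximum principle and Harnack's inequality \cite{Bo}, and its diffusion can enter every open set. Whether such media are visible from the boundary is much less understood. For the Heisenberg sub-Laplacian the determination of a potential was recently studied in \cite{Da1}, and is recorded as open in \cite{Da2}.
\bigskip

\noindent\textbf{Our setting and main results}\smallskip

\noindent We prove that the class of H\"ormander conductivities lies on the side of cloaking. Let $B_r\subset\R^n$ be the ball of radius $r$ centered at the origin.

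\begin{theorem}[A smooth hypoelliptic cloak]\label{thm:main}
For every sufficiently large $n$ there is a H\"ormander conductivity $\sigma$ on $\R^n$, equal to the identity near $\overline{B_1}$ and outside a compact subset of $B_2$, such that every solution of $\mathcal L_\sigma u=0$ in $B_2$ is constant in $B_1$.
\end{theorem}

\begin{corollary}[Boundary measurements]\label{cor:main}
Let $\sigma$ be as above and $\overline{B_2}\subset\Omega$.
\begin{enumerate}
\item[(a)] $\Lambda_\sigma$ does not change if $\sigma$ is replaced in $B_1$ by any bounded measurable field of symmetric nonnegative matrices.
\item[(b)] If $\phi>0$, $\phi-1\in C_0^\infty(B_1)$ and $q=\Delta\phi/\phi$, then $\mathcal L_\sigma+q$ and $\mathcal L_\sigma$ have the same Dirichlet-to-Neumann map.
\item[(c)] All points of $B_1$ have the same $\mathcal L_\sigma$-harmonic measure on $\partial\Omega$.
\end{enumerate}
\end{corollary}

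No change of variables explains (a), since the invariant $\int_\Omega(\det\sigma)^{1/(n-2)}$ can be made arbitrarily large.

\begin{remark}[About the scope of the result]
The coefficients cannot be analytic, since unique continuation would then hold \cite{Bo}. Our dimension is enormous and our $\sigma$ does not have constant rank, so we do not settle the Heisenberg problem of \cite{Da2}. The cloak hides its content; we do not claim that $\Lambda_\sigma$ is the map of a homogeneous medium.
\end{remark}

Our strategy is the following. On a cylinder we place a sequence of barriers, accumulating at two cross-sections, which damp high frequencies. Suppose that the transmission of the frequencies up to $R$ has been cancelled. Behind two more barriers the total transmission is of size $\exp(-R^{1-o(1)})$. We cancel it up to frequency $R^{20}$ by means of \emph{wires}, that is, chains of very small potentials which carry a signal through all the barriers at the much lower cost $\exp(-R^{1/4+o(1)})$. The signal travels in modes that oscillate along the center of a free nilpotent group. Such modes are very numerous and decay very slowly, and this has no elliptic counterpart. In the limit the transmission has finite rank. A finite-dimensional argument then reduces the rank to one.
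\bigskip

\noindent\textbf{Comparison with the existing literature}\smallskip

\noindent The closest earlier result on hypoelliptic operators is Bahouri's \cite{Ba}: unique continuation can fail for a sum of squares with a smooth potential. That result, like the elliptic examples of Pli\'s \cite{Pl} and Miller \cite{Mi}, produces \emph{one} solution vanishing on an open set. We borrow from \cite{Pl,Mi} the idea of moving to higher frequencies in a sequence of accumulating layers, but we have to treat all solutions simultaneously.

Daud\'e, Kamran and Nicoleau \cite{DKN} deduced from Miller's example nonuniqueness for H\"older metrics with \emph{local} data. With full data, nonuniqueness is known for smooth anisotropic conductivities at nonzero frequency \cite{DE}, for bounded measurable scalar conductivities \cite{O2}, and for smooth ones vanishing on a null set \cite{Re}. To our knowledge, Theorem \ref{thm:main} gives the first cloak whose conductivity is smooth and satisfies H\"ormander's condition everywhere.
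\bigskip

\noindent\textbf{Plan of the paper.} Section \ref{sec:prel} introduces the cylinder and its Green kernels. In Sections \ref{sec:scheme}--\ref{sec:step} we construct a medium with transmission of finite rank. Section \ref{sec:rank} reduces the rank to one, and Section \ref{sec:end} proves the results stated above.

\section{Preliminaries and known results}\label{sec:prel}

\subsection{A cross-section built on a free nilpotent group}

Let $\mathbb G$ be the free nilpotent group of step $k=10^5$ on $r\ge2(k+1)$ generators $X_1,\dots,X_r$, with layers $V_1,\dots,V_k$. Put $m=\dim V_k$ and $Q'=\sum_{i<k}i\dim V_i$. Witt's formula gives $Q'\le2r^{k-1}$ and $r^k-Q'\le km\le r^k$. Hence $Q'\le m$, and $m\sim r^k/k$ as $r\to\infty$. For every large $n$ we can therefore fix $r$ with $9m\le n\le10m$.

Let $F=\Gamma\backslash\mathbb G$ for a lattice $\Gamma$, so that $\dim F\le2m$. The center of $\mathbb G$ induces a free action $y\mapsto\theta y$ of $\T^m$ on $F$. Set
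\[
F_1=F\times S^{n'},\qquad F_2=F,\qquad N=F_1\times F_2,\qquad n'=n-1-2\dim F .
\]
The manifold $F\times F$ is parallelizable and $n>2\dim(F\times F)$. So it embeds in $\R^n$ with trivial normal bundle, and $N$ bounds a tubular neighbourhood of it.

Let $A_\nu$ ($\nu=1,2$) be the operator $-\sum X_i^2$ on $F_\nu$, with the Laplacian of the sphere included when $\nu=1$. Put $A=A_1+A_2\ge0$. All the manifolds $F_\nu$, $N$ carry their natural probability measures, $\|\cdot\|$ is the norm of $L^2(N)$, and $C,c>0$ depend only on $N$.

A function has \emph{momentum} $p=(p_1,p_2)\in\Z^m\times\Z^m$ if it transforms by $e^{ip\cdot\theta}$ under $\T^m\times\T^m$. We write $u^p$ for the component of $u$ with momentum $p$. The \emph{degree} of $u$ is the largest $|p|$ with $u^p\ne0$. Let $Z_\nu$ be the Laplacian of the $\nu$-th torus, which acts as multiplication by $|p_\nu|^2$.

A \emph{mode} is an eigenfunction $A\psi=\mu^2\psi$, $\mu\geq0$, with a single momentum. Let $\HH_R$ be the span of the modes with $\mu^2+|p|^2\le R^2$, and $\Pi_R$ the orthogonal projection onto it.

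By the subelliptic estimate \cite{Ho},
\begin{equation}\label{eq:sub}
\|u\|_{C^s}\le C_s\|(1+A)^{C_s}u\|\qquad\text{for every }s.
\end{equation}
Also, the kernel of $e^{-\tau A_\nu}$ is at least $c$ for $\tau\ge1$. For this and the other standard heat kernel bounds see \cite{VSC}.

\begin{lemma}[Few signals, many slow modes]\label{lem:modes}
\begin{enumerate}
\item[(a)] $\dim\HH_R\le CR^{14m}$ for $R\ge1$.
\item[(b)] For large $\lambda\in\Z^m$ there is an orthonormal family $\Psi_\lambda$ of at most $|\lambda|^C$ eigenfunctions of $-\sum X_i^2$ on $F$, with momentum $\lambda$, such that
\[
|\lambda|^c\le\mu\le|\lambda|^{2/k},\qquad\|\psi\|_\infty\le|\lambda|^C,\qquad\sum_{\psi\in\Psi_\lambda}|\psi(y)|^2\ge\tfrac14\quad\text{for all }y\in F.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The heat kernel on functions of momentum $p$ is obtained by integrating the positive heat kernel over the torus against a character. It is thus dominated by the kernel for $p=0$, whose trace at time $R^{-2}$ is at most $CR^{2Q'+n'}\le CR^{12m}$. There are $O(R^{2m})$ relevant momenta.

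(b) Let $h=|\lambda|^{1/k}$. Let $\Psi_\lambda$ be an orthonormal basis of eigenfunctions with momentum $\lambda$ and $\mu\le h^2$, and $P$ the projection onto its span. Only the last inequality is not immediate from \eqref{eq:sub}. Define
\[
\varphi(y\exp(v+z))=\chi(\delta_hv)e^{i\lambda\cdot z},\qquad v\in V_1\oplus\dots\oplus V_{k-1},\quad z\in V_k,
\]
where $\delta_h$ is the group dilation and $0\le\chi\le1$ is a fixed cutoff with $\chi(0)=1$. By homogeneity $\|A^s\varphi\|_\infty\le C_sh^{2s}$ for all $s$. So \eqref{eq:sub} gives $\|\varphi-P\varphi\|_\infty\le\frac12$ for large $h$. Hence $|P\varphi(y)|\ge\frac12$, while $\|\varphi\|\le1$, and the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\subsection{Green kernels on a cylinder}

In $(-\frac12,\frac12)$ take consecutive intervals $\dots,J_0,I_0,J_1,I_1,\dots$ with $|J_i|=|I_i|=2^{-|i|}/12$ and with $I_0$ centered at $0$. We call $J_i$ a \emph{junction} and $I_i$ a \emph{barrier}. A barrier has \emph{type} $1$ if $i$ is odd and type $2$ if $i$ is even.

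Let $\chi_i\in C_0^\infty(I_i)$ be rescaled copies of one bump function, equal to $1$ on the middle half of $I_i$. The functions $\beta_\nu=\sum_{I_i\text{ of type }\nu}2^{-i^2}\chi_i$ are smooth. On $(-1,1)\times N$ we consider the H\"ormander sum of squares
\[
L=-\partial_x^2+A+\beta_1(x)^2Z_1+\beta_2(x)^2Z_2 .
\]

Fix a large integer $R_0$. Let $\mathcal V$ be the space of functions of finite $L$-energy which vanish at $x=\pm1$ and satisfy the finitely many constraints
\begin{equation}\label{eq:cut}
\Pi_{R_0}u(0)=0 .
\end{equation}
A \emph{potential} is a smooth real function $q(x,y)$, vanishing on the barriers, with
\[
\|q\|_*:=\int\|q(x)\|_\infty\,dx\le\tfrac12 .
\]
Since $\|u(x)\|^2\le\frac12\int\|u'\|^2$, the form of $L+q$ is coercive. Its Green kernel $\G_q(x,x')$ sends $\varphi\in L^2(N)$ to $u(x)$, where $u\in\mathcal V$ is the variational solution with source $\delta_{x'}\otimes\varphi$. We use the following elementary properties.
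\smallskip

(G1) We have $\G_q(x,x')^*=\G_q(x',x)$. The operators $\G_q$ and $A^{1/4}\G_q$ have norm at most $1$, and $\G_q$ is $\frac12$-H\"older in $x$ with constant $1$. These facts follow from the energy bound. Moreover
\[
\G_{q+w}(x,x')=\G_q(x,x')-\int\G_q(x,t)\,w(t)\,\G_{q+w}(t,x')\,dt ,
\]
and iteration gives a convergent Neumann series.
\smallskip

(G2) A solution of the homogeneous problem on $(b,1)$, vanishing at $1$, is given by a Poisson operator: $u(x)=\K_q(x,b)u(b)$. This operator depends only on $q|_{(b,1)}$ and has an analogous Neumann series, so $\|\K_q\|\le2$. The same holds on $(-1,a)$. Consequently
\begin{equation}\label{eq:fact}
\G_q(x',x)=\K_q(x',b)\,\G_q(b,a)\,\K_q(x,a)^*\qquad(x<a\le b<x').
\end{equation}

(G3) The \emph{free} operators ($\G_0$, $\K_0$ and the Green kernels of subintervals with $q=0$) act on each mode by a number in $[0,1]$. This number is at most $2e^{-\rho\ell}$ if $\mu^2+\beta_1^2|p_1|^2+\beta_2^2|p_2|^2\ge\rho^2$ on an interval of length $\ell$ between the two points. In particular, by \eqref{eq:sub}, $\G_0(x,x')$ maps measures into $C^s$ with norm at most $C_s|x-x'|^{-C_s}$.
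\smallskip

(G4) Let $\G^\circ$ be the free kernel without the constraints \eqref{eq:cut}. It agrees with $\G_0$ on $\HH_{R_0}^\perp$. The Feynman--Kac formula in the variable $x$ gives
\[
\G^\circ(x,x')=\int e^{-\tau A-\tau_1Z_1-\tau_2Z_2}\,d\mathfrak m(\tau,\tau_1,\tau_2),\qquad\mathfrak m\ge0,\quad\text{of mass at most }\tfrac12 .
\]
Here $\tau$ is the duration of a killed Brownian path from $x$ to $x'$, and $\tau_\nu$ is the integral of $\beta_\nu^2$ along it. Suppose that $x$, $x'$ lie in the middle halves of $J_i$, $J_{i+1}$ and that $I_i$ is not of type $\nu$. Considering the paths that stay in $J_i\cup I_i\cup J_{i+1}$, we get
\begin{equation}\label{eq:FK}
\mathfrak m\{1\le\tau\le2,\ \tau_\nu=0\}\ge\exp(-C4^{|i|}).
\end{equation}
Also, $\G^\circ$ has norm at most $\frac12$ on $L^1$ and on $L^\infty$. By the Neumann series,
\begin{equation}\label{eq:L1}
\|\G_q(x,x')\|_{L^1\to L^1}\le R_0^C\qquad\text{if }\|q\|_*\le2\exp(-R_0^{1/5}).
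\end{equation}

\subsection{Two standard lemmas}

The first is a logarithmic convexity estimate in the spirit of \cite{AN}, proved mode by mode as in \cite{KSU}.

\begin{lemma}\label{lem:carl}
Write $J_i=[\alpha,\alpha+8\ell]$ and let $\xi\in[\alpha+4\ell,\alpha+6\ell]$. Let $u$ solve the homogeneous problem for $L+q$ on $(\alpha,1)$, with $u(1)=0$. Then, for $x\in[\alpha+2\ell,\alpha+3\ell]$ and $\tau\ge1$,
\[
\|u(x)\|\le C\ell^{-1}\big(e^{-\tau\ell}\sup\|u\|+e^{\tau}\|u(\xi)\|\big).
\]
\end{lemma}

\begin{proof}
Define a fundamental solution $E$ of $-\partial_x^2+A$ as $e^{-\mu|x|}/(2\mu)$ on the modes with $\mu\ge\tau$, and as $\mathbf 1_{x<0}\sinh(\mu x)/\mu$ on the others. Then $\|E(x)\|,\|E'(x)\|\le e^{-\tau x}$ for $|x|\le1$. Take $\chi\in C_0^\infty(J_i)$ equal to $1$ on $[\alpha+\ell,\xi]$. We have
\[
\chi u=E*\big(-q\chi u-2(\chi'u)'+\chi''u\big).
\]
Absorbing the first term gives $\sup e^{\tau x}\|\chi u\|\le2\int e^{\tau t}(2|\chi'|+|\chi''|)\|u\|\,dt$. Finally, $\|u(t)\|\le2\|u(\xi)\|$ for $t\ge\xi$ by (G2).
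\end{proof}

A linear map is \emph{$K$-onto} if every $v$ has a preimage of norm at most $K\|v\|$. This property is stable, with $2K$ in place of $K$, under perturbations of norm at most $1/(2K)$.

\begin{lemma}[Graves \cite{Gr}]\label{lem:graves}
Let $\Phi$ be a $C^2$ map from the ball $\|t\|\le\frac14$ of a finite-dimensional normed space into another such space, with $\|D^2\Phi\|\le2$. Suppose that $D\Phi(0)$ is $K$-onto, $K\ge1$, and that $\|\Phi(0)\|\le(4K)^{-2}$. Then $\Phi(t)=0$ for some $\|t\|\le2K\|\Phi(0)\|$, and $D\Phi(t)$ is $2K$-onto.
\end{lemma}

\section{Construction of the cloak}

\subsection{The inductive scheme}\label{sec:scheme}

The core of the paper is the following result.

\begin{theorem}[Vanishing transmission]\label{thm:shield}
If $R_0$ is large enough, there is a potential $q$, supported in $\{|x|\le\frac12\}$, such that $\G_q(x',x)=0$ whenever $x\le-\frac12$ and $x'\ge\frac12$.
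\end{theorem}

Let $R_j=R_0^{20^j}$. Let $c_i$ be the midpoint of $J_i$, and put
\[
\xi_i^j=c_i+\tfrac14|J_i|(1-2^{-j}),\qquad a_0=b_0=0,\qquad a_{j+1}=\xi^j_{-2j-1},\qquad b_{j+1}=\xi^{j+1}_{4j+4}.
\]
We regard
\[
\Phi_j(q)=\Pi_{R_j}\G_q(b_j,a_j)\Pi_{R_j}
\]
as an element of the space of real operators on $\HH_{R_j}$. We shall construct potentials $q_j$ with the following properties.

\begin{itemize}
\item[(H1)] $q_j$ is supported in $\{a_j\le x\le b_j\}$. In $J_i$, $i\ne4j$, its $x$-support lies in $[c_i-\frac18|J_i|,\ \xi_i^j-2^{-j-3}|J_i|]$. In $J_{4j}$ it lies in $[c_{4j},\xi_{4j}^j]$, and $\|q_j\mathbf 1_{J_{4j}}\|_*\le\exp(-R_j^{1/100})$.
\item[(H2)] $q_j$ has degree at most $R_j^{100}$, and $\|q_j\|_*\le\sum_{i<j}\exp(-R_i^{1/5})$.
\item[(H3)] $\Phi_j(q_j)=0$.
\item[(H4)] If $j\ge1$, there are finitely many smooth real \emph{controls} $g_\alpha$, supported in $\{c_{4j}\le x\le b_j\}$, of degree at most $R_j^{100}$ and with $\|g_\alpha\|_*\le1$, such that the differential at $0$ of $\ell^1\ni t\mapsto\Phi_j(q_j+\sum t_\alpha g_\alpha)$ is $\exp(R_j^{1/60})$-onto.
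\end{itemize}
They hold for $q_0=0$, because \eqref{eq:cut} makes $\Phi_0$ vanish \emph{identically}.

In the passage from $j$ to $j+1$ we write $R=R_j$. We call a quantity
\[
\emph{tame}\ \text{ if it is at most }\exp(R^{1/10+o(1)}),\qquad\emph{negligible}\ \text{ if it is at most }\exp(-R^{1-o(1)}).
\]
Here $o(1)\to0$ as $R\to\infty$, uniformly in $R_0$, in $j$ and in all choices made. For bounds in $C^s$ it may depend on $s$. Since $j\le\log\log R$, we have $2^{C(j+1)^2}=R^{o(1)}$. In particular, a product of $O(j+1)$ uniformly tame factors is tame. We fix $R_0$ so large that the finitely many resulting inequalities used below hold for all $R\ge R_0$.

\begin{proposition}[Inductive step]\label{prop:step}
If $q_j$ satisfies \emph{(H1)--(H4)}, there is $q_{j+1}$ satisfying them for $j+1$. For each $s$, the $C^s$ norms of the new controls and of $\exp(R^{1/4})(q_{j+1}-q_j)$ are tame.
\end{proposition}

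Before proving it we record three selection rules.

\begin{lemma}\label{lem:rules}
Let $q$ be a potential of degree at most $R^{100}$, and let $I_i$, $|i|\le4j+4$, be a barrier of type $\nu$.
\begin{enumerate}
\item[(i)] Up to a negligible error, $\G_q(x,x')$ changes momenta by at most $R^{101}$.
\item[(ii)] If $I_i$ separates $x$ from $x'$, the free operators between $x$ and $x'$ are negligible on the modes with $\mu^2+|p_\nu|^2\ge R^2/4$. The same is true for either half of $I_0$. Moreover, $\G_q(x,x')$ is negligible on the momenta with $|p_\nu|\ge2R^{101}$.
\item[(iii)] If $I_i$ separates $x'$ from the support of $q$, then $\G_q(x,x')-\G_0(x,x')$ is negligible on the modes with $\mu^2+|p_\nu|^2\ge R^2/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the Neumann series around $\G_0$, the terms with more than $R$ factors $q$ have a negligible sum. This gives (i). The claim on the free operators is (G3), and it implies (iii) by (G1). For the last claim of (ii), note that in each remaining term some free factor crosses $I_i$, and that it does so with $|p_\nu|\ge R^{101}$.
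\end{proof}

Barriers of both types together stop every mode outside $\HH_R$. Hence \eqref{eq:fact}, (H1) and (H3) show that
\begin{equation}\label{eq:oldsmall}
\G_{q_j}(x',x)\ \text{ is negligible if $x$ is to the left of $I_{-2j-1}$ and $x'$ to the right of $I_{4j+1}$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:shield}]
By Proposition \ref{prop:step}, $q_j$ converges in every $C^s$ to a potential $q$. By (G1), $\G_{q_j}\to\G_q$. Now let $j\to\infty$ in \eqref{eq:oldsmall}.
\end{proof}

\subsection{Wires}

From now on $q=q_j$, and we set
\[
i_-=-2j-1,\qquad i_+=4j+4,\qquad\xi_i=\xi_i^j\ \ (i_-\le i<i_+),\qquad\xi_{i_+}=b_{j+1},
\]
and $G_i=\G_q(\xi_{i+1},\xi_i)$. For $\lambda\in\Z^m$ put $\lambda^i=(0,\lambda)$ if $i$ is odd and $\lambda^i=(\lambda,0)$ if $i$ is even. Thus $\lambda^i$ is not affected by the barrier $I_i$, but it is stopped by $I_{i-1}$ and $I_{i+1}$. We write $\Psi^i$ for the family $\Psi_\lambda$ of Lemma \ref{lem:modes}, viewed as a family of modes on $N$ with momentum $\lambda^i$.

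\begin{proposition}[Existence of wires]\label{prop:wire}
Let $R^{1000}\le|\lambda|\le R^{1700}$ and $y,z\in N$. There are functions $f_i$ on $N$ $(i_-<i<i_+)$ with tame $C^s$ norms, and a point $z'=(z_1,\theta z_2)$ with $|\theta|\le R^{-40}$, such that:
\begin{enumerate}
\item[(a)] $f_i$ has a single momentum, within $R^{927}$ of $\lambda^i-\lambda^{i-1}$, and equal to $\lambda^i-\lambda^{i-1}$ for $i=-2j$ and $i=4j+1$;
\item[(b)] $1/|W(z',y)|$ is tame, where $W(\cdot,\cdot)$ is the kernel of
\[
W=G_{i_+-1}\,f_{i_+-1}\,G_{i_+-2}\cdots f_{i_-+1}\,G_{i_-}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The modes in $\Psi^i$ satisfy $R^c\le\mu\le R^{1/20}$. The points $\xi_i$ with $i\le-2j$ or $i\ge4j+2$ are at distance at least $R^{-o(1)}$ from the support of $q$. By (G1) and (G3), the Green operators are smoothing there, with tame bounds. In particular $W$ has a kernel with tame $C^1$ norm.
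\smallskip

\emph{Step 1: the start.} Let $U_{-2j}$ be the part of $G_{i_-}\delta_y$ with momenta within $R^{102}$ of $\lambda^{i_-}$. Define successively $U_{i+1}=G_i(f_iU_i)$. Given (a), Lemma \ref{lem:rules} shows that $W\delta_y=U_{i_+}$ up to a negligible error.

Choose $\psi\in\Psi^{i_-}$ with $|\psi(y)|\ge R^{-C}$. By Lemma \ref{lem:rules}(iii), $G_{i_-}^*\psi$ equals $\G^\circ(\xi_{i_-},\xi_{-2j})\psi$ up to a negligible error in $C^0$. By \eqref{eq:FK}, the component of $U_{-2j}$ with momentum $\lambda^{i_-}$ therefore has norm at least $\exp(-3R^{1/10})$.
\smallskip

\emph{Step 2: crossing the existing medium.} Let $-2j\le i\le4j+1$ and $U=U_i$. Assume inductively that $\|U\|$ and $\|A^{1/4}U\|$ are at most $R^C$, and that up to a negligible error the momenta of $U$ lie within $S_i=3^{i+2j}R^{102}$ of $\lambda^{i-1}$.

For $i=-2j$ and $i=4j+1$ put $p=\lambda^{i-1}$. Otherwise let $U^p$ be the largest component of $U$, so that $\|U\|\le R^C\|U^p\|$. Put $\kappa=\min(1,\|U^p\|)$, and assume that $1/\kappa$ is tame.

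By Lemma \ref{lem:modes}(b) there is $\psi\in\Psi^i$ with $\int|\psi|^2|U^p|^2\ge R^{-C}\|U^p\|^2$. Put
\[
f=\psi\,\overline{\Pi_\Lambda U^p},\qquad\Lambda=(R/\kappa)^C,\qquad s=fU .
\]
Since $|\psi|^2$ has momentum $0$, for $C$ large in the definition of $\Lambda$ we obtain
\begin{equation}\label{eq:source}
|\langle s,\psi\rangle|\ge R^{-C}\|U^p\|^2,\qquad\|s\|_{L^1}\le R^C\|U^p\|\,\|U\| .
\end{equation}

Let $u=\G_q(\cdot,\xi_i)s$ and $\eta(x)=\langle u(x),\psi\rangle$. The constraints \eqref{eq:cut} do not involve $\psi$. Let $g$ be the function on $[-1,\xi_i]$ with $L(g\psi)=0$, $g(-1)=0$ and $g(\xi_i)=1$. Then $0\le g'(\xi_i)\le R^C$, and integration by parts gives
\begin{equation}\label{eq:jump}
\langle s,\psi\rangle=g'(\xi_i)\eta(\xi_i)-\eta'(\xi_i+)+\int_{-1}^{\xi_i}g\,\langle qu,\psi\rangle\,dx .
\end{equation}
By \eqref{eq:L1}, the integral is at most $R^C\|s\|_{L^1}\int g\,\|q(x)\|_\infty\,dx$. There are three cases.
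\begin{itemize}
\item For $i=-2j$ it is zero.
\item For $i=4j+1$ it is negligible, because $I_{i-1}$ stops $\psi$.
\item Otherwise $g(x)\le2e^{-\mu(\xi_i-x)}$ and (H1) show that $\int g\|q\|_\infty$ is smaller than every power of $R^{-1}$, while $\|s\|_{L^1}\le R^C\|U^p\|^2$.
\end{itemize}
In each case \eqref{eq:source} and \eqref{eq:jump} yield $|\eta(\xi_i)|+|\eta'(\xi_i+)|\ge R^{-C}\kappa^2$.

Write $J_{i+1}=[\alpha,\alpha+8\ell]$. By (H1), $\eta''=\mu^2\eta$ on $(\xi_i,\alpha+3\ell)$. So $|\eta|\ge R^{-C}e^{-2\mu}\kappa^2$ at some point of $[\alpha+2\ell,\alpha+3\ell]$. Since $\sup\|u\|\le(R/\kappa)^C$, Lemma \ref{lem:carl} with a suitable $\tau$ gives
\begin{equation}\label{eq:onward}
\|u(\xi_{i+1})\|\ge(\kappa e^{-\mu}/R)^{C/\ell}.
\end{equation}
If $i=4j$, there is no potential to the right of $\xi_i$, and Lemma \ref{lem:carl} applies to $\eta\psi$ itself. Then \eqref{eq:onward} holds for the component of momentum $\lambda^{4j}$, as required at the next junction.

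We take $f_i=f/\max(1,\|f\|_\infty)$. Its momentum is $\lambda^i-p$. The assumptions on $U$ pass to $U_{i+1}$ by (G1) and Lemma \ref{lem:rules}(i). At each of the $6j+2$ junctions, $\log(1/\kappa)+R^{1/10}$ is multiplied by at most $2^{C(j+1)}$. Hence all the $1/\kappa$ are uniformly tame, and so are the $C^s$ norms of the $f_i$, by \eqref{eq:sub}.

We arrive at $U_{4j+2}$. It has tame $C^s$ norms, $1/\|U_{4j+2}\|_\infty$ is tame, and up to a negligible error its momenta lie within $R^{103}$ of $\lambda^{4j+1}$.
\smallskip

\emph{Step 3: steering to the target.} Let $i\in\{4j+2,4j+3\}$. We describe the case of odd $i$; for even $i$, exchange $F_1$ and $F_2$. Suppose that $U$ has tame $C^s$ norms and momenta within $S$ of $(\lambda,0)$, where $S\in\{R^{103},R^{309}\}$. Suppose also that $1/|U(w)|$ is tame at a point $w=(w_1,w_2)$. We claim that there are $f$, with tame $C^s$ norms and a single momentum within $3S^2R$ of $(-\lambda,\lambda)$, and $|\theta^*|\le R^{-40}$, such that
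\begin{equation}\label{eq:steer}
1/|G_i(fU)(z_1,\theta^*w_2)|\quad\text{is tame.}
\end{equation}

Let $\pi(\theta)=\prod_{\iota=1}^m\cos^{2S}(\theta_\iota/2)$, and let $\theta^*$ maximize $|U(w_1,\theta w_2)|\pi(\theta)$. Then $\pi(\theta^*)\ge e^{-R}$, so $|\theta^*|\le2(R/S)^{1/2}\le R^{-40}$. Put $w_2^*=\theta^*w_2$, and let $\Theta$ be the function on $N$ obtained by evaluating the kernel of $\G^\circ(\xi_{i+1},\xi_i)$ at $(z_1,w_2^*)$. Define
\[
\omega_0(\theta)=U(w_1,\theta w_2^*)\,\pi(\theta+\theta^*),\qquad\gamma(\theta)=\Theta(w_1,\theta w_2^*).
\]
The trigonometric polynomial $\omega_0$ has degree at most $2S$ in each variable, and $|\omega_0(0)|=\|\omega_0\|_\infty\ge|U(w)|$. By (G4),
\[
\hat\gamma(p)=\int e^{-\tau A_1-\tau_1Z_1}(z_1,w_1)\;e^{-\tau_2|p|^2}\sum_\psi e^{-\tau\mu^2}|\psi(w_2^*)|^2\,d\mathfrak m\ \ge\ 0,
\]
where $\psi$ runs over an eigenbasis on $F_2$ of momentum $p$. By \eqref{eq:FK} and Lemma \ref{lem:modes}(b), $1/\hat\gamma(-\lambda)$ is tame.

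With the weight $\varrho(p)=\exp(-|p+\lambda|_1/S^2)$ we have
\begin{equation}\label{eq:weight}
\sum_p\varrho(p)\,\widehat{\omega_0\gamma}(p)=\sum_p\varrho(p)\hat\gamma(p)\sum_a\hat\omega_0(a)\frac{\varrho(p+a)}{\varrho(p)} .
\end{equation}
The last quotient is a product of $m$ functions of one variable $a_\iota$, each equal to $1+O(1/S)$ for $|a_\iota|\le2S$. By Plancherel's theorem, each of them is given on this range by the Fourier coefficients of a measure within $CS^{-1/2}$ of $\delta_0$ in total variation. So the inner sum is $\omega_0(0)(1+O(S^{-1/2}))$. Since $\hat\gamma\ge0$, the modulus of \eqref{eq:weight} is at least $\frac12|\omega_0(0)|\hat\gamma(-\lambda)$.

The terms on the left with $|p+\lambda|_1>S^2R$ are negligible. Also, multiplication by $\pi$ only averages Fourier coefficients at distance $O(S)$. Therefore $\theta\mapsto(U\Theta)(w_1,\theta w_2^*)$ has a Fourier coefficient with tame reciprocal within $2S^2R$ of $-\lambda$. The components of $\Theta$ with $|p_1|\ge R$ are negligible. Hence $1/\|(U\Theta)^{p'}\|_\infty$ is tame for some $p'$ within $3S^2R$ of $(\lambda,-\lambda)$. By the $C^1$ bounds, $1/\|(U\Theta)^{p'}\|$ is tame as well.

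Take $f=\overline{(U\Theta)^{p'}}$, so that $\int\Theta fU=\|(U\Theta)^{p'}\|^2$. By Lemma \ref{lem:rules}(iii), applied to $I_{i-1}$, we may replace $G_i$ by $\G^\circ$ on $fU$ with an error negligible in every $C^s$. This proves \eqref{eq:steer}. It also shows that, up to such an error, $G_i(fU)$ has momenta within $S^3$ of $(0,\lambda)$.

We apply the claim at $i=4j+2$, which brings the second coordinate to $z_2$. We then apply it at $i=4j+3$, which brings the first coordinate to $z_1$ and replaces $z_2$ by $\theta z_2$. This proves (b).
\end{proof}

\subsection{Proof of the inductive step}\label{sec:step}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Put $R_+=R^{20}$, $\HH_+=\HH_{R_+}$, $\Pi_+=\Pi_{R_+}$ and $M=R^{1000}$. Write $a=a_j$, $b=b_j$, $a_+=a_{j+1}$, $b_+=b_{j+1}$.
\smallskip

\emph{Step 1: one wire for each pair of sample points.} By maximizing a determinant, choose a set $Y\subset N$ of $\dim\HH_+$ points whose Lagrange basis in $\HH_+$ is bounded by $1$. Let $Y'$ consist of the points $(y_1,\theta y_2)$ with $y\in Y$ and $\theta$ in an $R_+^{-2}$-net of $\T^m$. By Lemma \ref{lem:modes}(a), $|Y||Y'|\le R_+^{31m}$. So we can assign to the pairs $(y,z)\in Y\times Y'$ distinct labels
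\[
\lambda\in M\cdot\{1,\dots,R_+^{31}\}^m .
\]
Proposition \ref{prop:wire} provides $f_i^\lambda$, $W_\lambda$ and $z'_\lambda$. We write $y_\lambda=y$.

Fix $y$. By Bernstein's inequality on the torus, every $\varphi\in\HH_+$ satisfies $\|\varphi\|_\infty\le2|Y|\max|\varphi(z'_\lambda)|$, the maximum being taken over the labels with $y_\lambda=y$. Using the Lagrange basis in one variable and duality in the other, we see that the map
\begin{equation}\label{eq:sample}
\ell^1\ni t\longmapsto\sum_\lambda t_\lambda\,\varphi(y_\lambda)\,\varphi'(z'_\lambda)
\end{equation}
is $R^C$-onto the real bilinear forms on $\HH_+$.

Take smooth probability densities $d$, $d'$ concentrated near $y_\lambda$, $z'_\lambda$, at a scale whose reciprocal is tame and sufficiently large. Let $f^\lambda_{i_-}$ be the part of $d$ with momenta within $R^{930}$ of $\lambda^{i_-}$. Let $f^\lambda_{i_+}$ be the part of $d'/W_\lambda(z'_\lambda,y_\lambda)$ with momenta within $R^{930}$ of $-\lambda^{i_+-1}$.

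By Lemma \ref{lem:rules}, up to a negligible error $W_\lambda$ accepts only momenta within $R^{102}$ of $\lambda^{i_-}$, and produces only momenta within $R^{928}$ of $\lambda^{i_+-1}$. The two truncations thus have a negligible effect. For unit vectors $\varphi,\varphi'\in\HH_+$ we get
\begin{equation}\label{eq:rankone}
\int_N\varphi'\,f^\lambda_{i_+}\,W_\lambda(f^\lambda_{i_-}\varphi)=\varphi(y_\lambda)\,\varphi'(z'_\lambda)+O(e^{-R^{1/10}}).
\end{equation}

Let $\zeta_i\ge0$ be bumps of integral $1$, supported in $[\xi_i-\delta,\xi_i]$ for $i>i_-$ and in $[\xi_{i_-},\xi_{i_-}+\delta]$ for $i=i_-$. The number $1/\delta$ is tame and will be fixed in Step 4. Define
\[
w_i=2\zeta_i(x)\sum_\lambda\operatorname{Re}f_i^\lambda\quad(i_-\le i<i_+),\qquad g_\lambda=2\zeta_{i_+}(x)\operatorname{Re}f^\lambda_{i_+},\qquad\varepsilon=\exp(-R^{1/4}).
\]
These functions have degree at most $R_+^{100}$ and tame $C^s$ norms. Their norms $\|\cdot\|_*$ are tame and independent of $\delta$.
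\smallskip

\emph{Step 2: restoring the old cancellation.} By (H3), (H4) and Lemma \ref{lem:graves}, there is a combination $v$ of the old controls, with coefficients of $\ell^1$ norm $\varepsilon\cdot(\text{tame})$, such that
\begin{equation}\label{eq:retune}
\Phi_j(q^\flat)=0,\qquad q^\flat=q+v+\varepsilon\sum_{i=-2j}^{4j+1}w_i .
\end{equation}
For $j=0$ we take $v=0$. Put $q^\sharp=q^\flat+\varepsilon(w_{4j+2}+w_{4j+3})$ and $\tilde q=q^\sharp+\varepsilon w_{i_-}$.
\smallskip

\emph{Step 3: $\Phi_{j+1}(\tilde q)$ is negligible.} Call $p_1+p_2$ the \emph{total momentum}. Let $Q$ and $Q_1$ be the projections onto $|p_1+p_2|\le R^{950}$ and $|p_1+p_2|\le R^{960}$. Multiplication by $q^\flat$ or $q^\sharp$ changes the total momentum by at most $R^{930}$. So, up to a negligible error, their Green operators change it by at most $R^{931}$.

To the right of $b$, the potential $q^\flat$ reduces to $\varepsilon w_{4j+1}$, whose momenta are exactly $\pm(\lambda,-\lambda)$. Hence $\K=\K_{q^\flat}(x',b)$ preserves the total momentum, and also $p_1$ modulo $M\Z^m$. We claim that $\K Q_1(1-\Pi_R)$ is negligible when $x'$ is to the right of $I_{4j+1}$. Split the modes in the range of $Q_1(1-\Pi_R)$ into two classes.
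\begin{itemize}
\item Those with $\mu^2+|p_2|^2\ge R^2/4$ are stopped by $I_{4j}$ (by its right half if $j=0$) before they meet the potential.
\item The others satisfy $R/2\le|p_1|\le M/4$, so $\operatorname{dist}(p_1,M\Z^m)\ge R/2$. This property is preserved, and they are stopped by $I_{4j+1}$.
\end{itemize}
The claim follows. The same argument applies to $\K_{q^\flat}(x,a)$ for $x\in J_{i_-}$, since to the left of $a$ there is only $\varepsilon w_{-2j}$.

By \eqref{eq:fact}, for such $x$ and $x'$ and up to negligible errors,
\[
Q\,\G_{q^\flat}(x',x)=\K\,Q\,\Pi_R\,\G_{q^\flat}(b,a)\,\Pi_R\,Q_1\,\K_{q^\flat}(x,a)^* ,
\]
and the right side is zero by \eqref{eq:retune}. Now
\[
\G_{q^\sharp}(b_+,x)=\G_{q^\flat}(b_+,x)-\int\G_{q^\sharp}(b_+,t)\,(q^\sharp-q^\flat)(t)\,\G_{q^\flat}(t,x)\,dt .
\]
After multiplying on the left by $\Pi_+$, we may insert $Q$ in front of each $\G_{q^\flat}$. So $\Pi_+\G_{q^\sharp}(b_+,x)$ is negligible for all $x\in J_{i_-}$. Since $\tilde q-q^\sharp$ is supported in $J_{i_-}$, one more application of (G1) shows that $\Phi_{j+1}(\tilde q)$ is negligible.
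\smallskip

\emph{Step 4: the differential is onto.} We have
\[
D\Phi_{j+1}(\tilde q)[g_\lambda]=-\int\Pi_+\,\G_{\tilde q}(b_+,t)\,g_\lambda(t)\,\G_{\tilde q}(t,a_+)\,\Pi_+\,dt .
\]
Expand both kernels around $\G_{q+v}$. The terms with more than $6j+5$ factors $\varepsilon w_i$ contribute $\varepsilon^{6j+6}\cdot(\text{tame})$. In the other terms, split $g_\lambda$ and each $w_i$ into their summands and the complex conjugates of these. The number of resulting terms is tame.

By Lemma \ref{lem:rules}(i), along each term the momentum stays within $R^{931}$ of a well defined point of $M\Z^{2m}$, which we call the \emph{coarse momentum}. It is zero at both ends. By Lemma \ref{lem:rules}(ii), a term is negligible unless the $\nu$-th coarse component vanishes whenever a barrier of type $\nu$ is crossed. In particular, no single Green factor crosses two consecutive barriers with nonzero coarse momentum.

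The total coarse momentum is changed only by $w_{i_-}$ and by $g_\lambda$, and $g_\lambda$ changes it by $\pm\lambda\ne0$. So it is nonzero along a whole stretch joining $g_\lambda$ to a factor $w_{i_-}$. This stretch must have a factor in every intermediate junction. It therefore uses all $6j+5$ available factors, one in each junction and in order. The rule on barriers then forces all of them to have the label $\lambda$, and to be either all conjugated or all unconjugated.

If the stretch comes after $g_\lambda$, the term contains $\G_{q+v}(t,a_+)$ with $t\in J_{i_+}$. By \eqref{eq:oldsmall} this factor has norm $\varepsilon\cdot(\text{tame})$. If the stretch comes before $g_\lambda$, we obtain the wire $W_\lambda$ and its conjugate. In these two terms replace $q+v$ by $q$, and each integration variable by the corresponding $\xi_i$. By (G1) the error is $\varepsilon^{6j+5}(\varepsilon+\delta^{1/2})\cdot(\text{tame})$. We fix $\delta$ so small that this is $O(\varepsilon^{6j+5}e^{-R^{1/10}})$.

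It remains to consider the end factors $\G_q(a_+,a_+)\Pi_+$ and $\G_q(b_+,b_+)\Pi_+$. Barriers of both types separate $a_+$ and $b_+$ from the support of $q$. By Lemma \ref{lem:rules}(iii), the end factors coincide up to negligible errors with their compressions $E_-$, $E_+$ to $\HH_+$. These are real and symmetric. Testing the variational problem with $\chi(x)\varphi$, for a fixed cutoff $\chi$ vanishing at $0$ and $\pm1$, gives $E_\pm\ge cR_+^{-2}$. By \eqref{eq:rankone}, for real unit vectors $\varphi,\varphi'\in\HH_+$,
\[
\langle D\Phi_{j+1}(\tilde q)[g_\lambda]\varphi,\varphi'\rangle=\varepsilon^{6j+5}\Big(2(E_-\varphi)(y_\lambda)\,(E_+\varphi')(z'_\lambda)+O(e^{-R^{1/10}})\Big).
\]
Divide the $g_\lambda$ by a common tame number so that $\|g_\lambda\|_*\le1$. By \eqref{eq:sample}, the differential with respect to these controls is $\exp(R^{1/4+o(1)})$-onto.
\smallskip

\emph{Step 5: conclusion.} By Steps 3 and 4, Lemma \ref{lem:graves} gives a negligible $t$ such that $q_{j+1}=\tilde q+\sum t_\lambda g_\lambda$ satisfies (H3). It also gives (H4), because $R^{1/3}=R_+^{1/60}$. Properties (H1) and (H2) are clear from the construction. So are the $C^s$ bounds, since the old controls obey the bounds of the previous step.
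\end{proof}

\subsection{From finite rank to rank one}\label{sec:rank}

In this section all functions are real.

\begin{definition}
A \emph{layer} is a H\"ormander conductivity on a compact cylinder $[\alpha,\beta]\times N$ which is positive definite near both faces. For $f\in H^{1/2}(N)$, let $Tf$ be the trace on the right face of the energy minimizer having trace $f$ on the left face. The \emph{rank} of the layer is the rank of $T$.
\end{definition}

The function $Tf$ is smooth, and $T1=1$. We have $f\in\ker T$ exactly when some solution has trace $f$ on the left face and zero Cauchy data on the right face.

\begin{proposition}\label{prop:finite}
There is a layer of finite rank.
\end{proposition}

\begin{proof}
Let $q$ be as in Theorem \ref{thm:shield}, and let $\phi$ solve $(L+q)\phi=0$ with $\phi=1$ at $x=\pm1$ and no constraint. By (G4) and the Neumann series, $|\phi-1|\le\frac13$. By hypoellipticity, $\phi$ is smooth in the interior. Let $\sigma_0$ be the conductivity of $L$. The substitution $u=\phi v$ transforms the form of $L+q$ into that of $\phi^2\sigma_0$. On $[-\frac78,\frac78]\times N$, add to $\phi^2\sigma_0$ a sum of squares which is supported in $\{|x|>\frac34\}$ and is elliptic near the faces. This gives a layer.

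Let $v$ be the solution with Dirichlet data $(f,0)$, and suppose that $u=\phi v$ satisfies \eqref{eq:cut}. These are finitely many linear conditions on $f$. Take $\chi\in C_0^\infty(-\frac34,\frac34)$ equal to $1$ on $[-\frac58,\frac58]$. Then $(L+q)(\chi u)=s_-+s_+$, with $s_\pm$ supported in $\{\pm x\ge\frac58\}$. So $\chi u=\G_qs_-+\G_qs_+$. By Theorem \ref{thm:shield}, the first summand vanishes for $x\ge\frac12$ and the second for $x\le-\frac12$.

Define $v_+$ as $\phi^{-1}\G_qs_+$ for $x<\frac58$ and as $v$ for $x>\frac12$. The two definitions agree where both apply. The function $v_+$ vanishes on both faces, and $\phi v_+$ satisfies \eqref{eq:cut}. Moreover $v_+$ is orthogonal in energy to all functions with these two properties, hence to itself. So $v_+=0$, that is, $v=0$ for $x\ge\frac12$. Thus $f\in\ker T$.
\end{proof}

\begin{proposition}\label{prop:reduce}
If there is a layer of finite rank $D\ge2$, there is one of smaller rank.
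\end{proposition}

\begin{proof}
Join the given layer to its mirror image through a uniformly elliptic middle part $[0,1]\times N$. Let $\mathcal B(f,g)$ be the energy pairing of the solutions with Dirichlet data $(f,0)$ and $(0,g)$. If $Tf=0$, the first solution vanishes beyond the first layer, and $\mathcal B(f,\cdot)=0$. The same holds for $g$. So $\mathcal B$ is a bilinear form on the $D$-dimensional space $\mathcal U=\operatorname{ran}T$.

If $\det\mathcal B=0$, then $\mathcal B(f,\cdot)=0$ for all $f$ in a subspace of codimension less than $D$. For these $f$ the solution has zero Cauchy data on the far face, so the joined layer has rank less than $D$. The middle parts which join smoothly form a convex set, and $\mathcal B$ is continuous along its segments. It is therefore enough to obtain both signs of $\det\mathcal B$.

Choose $y_1,\dots,y_D\in N$ such that evaluation at these points is an isomorphism $\mathcal U\to\R^D$. Let $\varpi$ be a permutation, and take an isotopy $(\Xi_x)_{0\le x\le1}$ of $N$ with $\Xi_0=\mathrm{id}$ and $\Xi_1(y_\alpha)=y_{\varpi(\alpha)}$. Give the middle part the energy
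\[
\delta\Big(\int\omega(y)\,\big|\partial_x[u(x,\Xi_x(y))]\big|^2\,dx\,dy+\eta\int|\nabla u|^2\Big),
\]
where $\omega>0$ is smooth and $\delta,\eta>0$. Let $\delta Q_\eta(U,U')$ be its minimum for given traces $U,U'$.

As $\delta\to0$, first-order perturbation of the minimum shows that $\mathcal B(f,g)/\delta$ tends to the mixed term of $Q_\eta(Tf,Tg)$. As $\eta\to0$, we have $Q_\eta(U,U')\to\int\omega\,|U-U'\circ\Xi_1|^2$ for smooth traces. Here the lower bound is the Cauchy--Schwarz inequality, and the upper bound comes from linear interpolation in $x$. Finally, let $\omega$ approach $\sum\delta_{y_\alpha}$. We conclude that $-\mathcal B/\delta$ can be made arbitrarily close to
\[
(U,U')\longmapsto\sum_\alpha U(y_\alpha)\,U'(y_{\varpi(\alpha)}),
\]
whose determinant has the sign of $\varpi$.

The jumps at the two interfaces can be smoothed by uniformly elliptic conductivities converging boundedly almost everywhere. This changes $\mathcal B$ as little as we wish. Taking for $\varpi$ the identity and then a transposition, we obtain both signs.
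\end{proof}

\subsection{Proof of the main results}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:finite} and \ref{prop:reduce} there is a layer of rank one. Choose an embedded copy of $F\times F\times\R^{n'+1}$ in $B_2$, and let $t$ be the last coordinate. After a diffeomorphism with compact support in $B_2$, we may assume that $\overline{B_1}\subset\{|t|<1\}$.

Transport the energy of the layer to $\{1\le|t|\le2\}$, with the left face outside. The Jacobian only multiplies the vector fields by a positive function, so H\"ormander's condition is preserved. Extend the conductivity on both sides as a smooth positive definite matrix, equal to the identity near $\overline{B_1}$ and outside a compact subset of $B_2$. This defines $\sigma$.

Let $\mathcal L_\sigma u=0$ in $B_2$. Then $u$ is smooth. Since $T$ has rank one and $T1=1$, the trace of $u$ on $\{|t|=2\}$ is $c+f$, with $c$ constant and $f\in\ker T$. The solution in the layer corresponding to $f$ has zero Cauchy data on $\{|t|=1\}$. Its extension by zero is therefore a solution in $\{|t|<2\}$. By uniqueness for the Dirichlet problem, this extension is $u-c$. Hence $u=c$ in $B_1$.
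\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $u$ be the $\mathcal L_\sigma$-harmonic function with given values on $\partial\Omega$. By Theorem \ref{thm:main}, $\nabla u=0$ in $B_1$. So $u$ is a weak solution, and hence a minimizer, for every modified conductivity, and its energy is unchanged. This proves (a).

For (b), the function $\phi u$ solves $(\mathcal L_\sigma+q)(\phi u)=0$ and equals $u$ outside $B_1$. It is the only solution with its boundary values, because multiplication by $\phi$ transforms the form of $\phi^2\sigma$ into that of $\mathcal L_\sigma+q$. Assertion (c) restates that every such $u$ is constant in $B_1$.
\end{proof}

\end{document}
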